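\documentclass{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof} }{\hfill$\Box$\end{trivlist}}
\newenvironment{definition}{\begin{trivlist}\item[]{\bf Definition}\em }{\end{trivlist}}
\newenvironment{remark}{\begin{trivlist}\item[]{\bf Remark} }{\end{trivlist}}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\P{\mathbb P}
\def\H{\mathrm H}\def\IH{\mathrm{IH}}\def\O{\mathcal O}\def\T{\mathsf T}
\def\ord{\operatorname{ord}}\def\Sym{\operatorname{Sym}}\def\Br{\operatorname{Br}}
\def\la{\mathfrak a}

\begin{document}
\title{The Rozansky-Witten invariants of hyperk\"ahler fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a hyperk\"ahler fourfold with $b_2\geq 5$ has the Rozansky-Witten invariants and Chern numbers of one of the two known examples. Sawon's bound $b_{\Theta_2}\leq-144$ therefore improves to the sharp bound $b_{\Theta_2}\leq-432$ for every fourfold not of $K3^{[2]}$ type, and $b_2=8$ is impossible. We also show that the integral cohomology ring characterizes generalized Kummer fourfolds up to deformation.
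\end{abstract}

\section{Introduction}

Rozansky and Witten~\cite{rw} attached a curvature integral $b_\Gamma(M)$ to each hyperk\"ahler manifold $M$ of complex dimension $2n$ and each trivalent graph $\Gamma$ with $2n$ vertices. (For us, hyperk\"ahler manifolds are compact and simply connected, with $h^{2,0}=1$.) In dimension four there are two independent invariants. They come from the disjoint union $\Theta^2$ of two theta graphs and from the necklace $\Theta_2$ with two beads.

Sawon~\cite{sawon21} conjectured that the necklace invariants alternate in sign, and proved this for fourfolds by showing that
\begin{equation}\label{sawon}
b_{\Theta_2}(M)=-512+16b_2-4b_3\leq-144.
\end{equation}
The Hilbert scheme $S^{[2]}$ of a K3 surface gives $-144$, and the generalized Kummer fourfold $K_2(A)$ gives $-432$. The proof uses Guan's list of possible Betti numbers~\cite{guan}, which leaves fourteen values of $b_{\Theta_2}$ when $b_2\geq5$. We show that only the two known values occur.

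\begin{thm}\label{main}
Let $M$ be a hyperk\"ahler fourfold that is not deformation equivalent to $S^{[2]}$. Then
$$b_{\Theta_2}(M)\leq-432,$$
with equality if and only if $b_2\geq5$.
\end{thm}

When $b_2\geq5$ we can deform $M$ to a Lagrangian fibration over $\P^2$, whose fibres have a polarization of some type $(1,d)$. The proof then has three steps.
\begin{enumerate}
\item We bound the degree of the discriminant from below, using the Radon transform.
\item We bound it from above, using Siegel modular forms of small weight. This leaves only $d=2$, $5$, and $8$.
\item We exclude these using theta functions and fixed point formulas.
\end{enumerate}
For $d=3$ the upper bound is attained, and this determines the fibration.

\begin{thm}\label{kummer}
Let $M$ be a hyperk\"ahler fourfold with $b_2\geq5$ admitting a Lagrangian fibration with fibres of type $(1,3)$. Then $M$ is deformation equivalent to $K_2(A)$.
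\end{thm}

These theorems fall short of a classification of fourfolds in two respects. We prove nothing new when $b_2\leq4$, and we do not exclude the types $(1,3j^2)$ with $j\geq2$. Applications are given in Section~7, and Section~8 describes the earlier work on which our method builds.

\section{Lagrangian fibrations}

Put $N=248-b_2+b_3/4$. The formulas in Section~3 of~\cite{sawon21} become
$$b_{\Theta^2}(M)=16N,\qquad b_{\Theta_2}(M)=16(216-N),\qquad c_4[M]=12(252-N).$$
Guan~\cite{guan} proved that $4\mid b_3$, and that for $b_2\geq5$ the pair $(b_2,b_3)$ is one of
$$(23,0),\quad(8,0),\quad(7,0),\quad(7,8),\quad(6,\leq16),\quad(5,\leq36).$$
Fu, Wang, and Zheng~\cite{fwz4} proved that $b_2=23$ forces $M$ to be a deformation of $S^{[2]}$. In the other cases $240\leq N\leq252$, and we must show that $N=243$.

Assume that $b_2\geq5$. By the SYZ theorem~\cite{em,openai} and~\cite{hx}, we can deform $M$ to a projective manifold of Picard number two with a Lagrangian fibration $\pi:M\to B=\P^2$ (see Proposition~2.1 of~\cite{fwzlin}). We take a very general such deformation, so that the transcendental Hodge structure $\T$, of dimension $b_2-2$, has only scalar endomorphisms.

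Let $L=\pi^*\O(1)$, and let $\theta\in\mathrm{NS}(M)_\Q$ restrict to the primitive polarization of a smooth fibre, of type $(1,d)$. Let $\Lambda$ be the first homology lattice of that fibre, with alternating form $\langle\ ,\ \rangle$. For primitive $\gamma\in\Lambda$, define the divisor $\delta(\gamma)$ of $d$ by $\langle\Lambda,\gamma\rangle=\delta(\gamma)\Z$. The transvections of $\Lambda$ along $\gamma$ are the powers of
$$t_\gamma(x)=x+\langle x,\gamma\rangle\gamma/\delta(\gamma).$$

Fix a very general line $\ell\subset B$. The singular fibres over $\ell$ are reduced, of types I, II, III, or IV (Corollary~1.2 of~\cite{kos}). We use the local models of Hwang-Oguiso~\cite{ho} and Y.-J.~Kim, as presented in Lemmas~2.3 and~2.4 of~\cite{fwz4}, Section~2.3 of~\cite{fwz6}, and Lemma~4.1 of~\cite{fwzlin}. The symplectic form identifies the Hodge bundle with $T_B$ over the smooth locus. Write $t$ for a local coordinate on $\ell$, $z_1,z_2$ for linear coordinates on the fibres, and $\left(\begin{smallmatrix}\tau_1&\epsilon\\ \epsilon&\tau_2\end{smallmatrix}\right)$ for the period matrix in a suitable rational symplectic basis.

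\begin{itemize}
\item {\em Type $\mathrm I_k$.} The monodromy is $t_\gamma^k$. The fibre has $k$ components, and it is nodal along $k$ elliptic curves of $\theta$-degree $d/\delta(\gamma)$. As $t\to0$ we have $\tau_1\to i\infty$, and $dz_1,dz_2$ is a frame of $T_B$.
\item {\em Types II, III, IV.} Put $\mu=2,3,4$ respectively, and $\rho=12/\mu$. After the base change $t=s^\rho$ there is good reduction $(E\times E')/G$, and the monodromy has order $\rho$ on $E$ and is trivial on $E'$. The group $G$ is either trivial or the full fixed subgroup of $E$, of order $\mu-1$. The fibre is singular along $E'/G$, which has transverse Milnor number $\mu$ and degree $d/a$, where $a=\theta\cdot E$. The fibre is irreducible if $\mu=2$ or $G\neq0$. Here $\epsilon=O(s)$, and $s^{-1}dz_1,dz_2$ is a frame of $T_B$.
\end{itemize}

We count a fibre of the second kind as several nodal fibres. Choose a basis $e_1,e_2$ of $\H_1(E,\Z)\subset\Lambda$ such that $e_1/|G|$ generates $G$. Then $\delta(e_1)=a$ and $\delta(e_2)=a/|G|$. The group $\Gamma_E$ generated by $t_{e_1}$ and $t_{e_2}$ is $\Gamma_1(|G|)\subset\mathrm{SL}_2(\Z)$, and it contains the local monodromy.

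\begin{definition}
The vanishing list of $\pi$ contains $k$ copies of $\gamma$ for each fibre of type $\mathrm I_k$. For each other singular fibre it contains the first $\mu$ terms of $e_1,e_2,e_1,e_2$ if $G=0$, and $e_1,e_2$ if $G\neq0$. We write $\nu$ for its length and $\nu_\delta$ for the number of entries with $\delta(\gamma)=\delta$.
\end{definition}

The next lemma is Sawon's degree formula~\cite{sawon08}, in the weighted form due to Ehrhard (see Section~2.3 of~\cite{fwz6}).

\begin{lemma}\label{degree}
We have $\sum_\delta\frac d\delta\,\nu_\delta=2\sqrt{dN}$. In particular, $dN$ is a square.
\end{lemma}

\begin{proof}
On $Y=\pi^{-1}(\ell)$ there is an exact sequence
$$0\to\pi^*\Omega_B\to T_Y\to\pi^*T_\ell\to\O_Z\to0,$$
where $Z$ is the critical scheme. Hence $\int c_2L\theta=\theta\cdot[Z]$, and by the local models this is the left-hand side. The Hitchin-Sawon formula~\cite{hs} says that $b_{\Theta^2}(M)\int\alpha^4=12(\int c_2\alpha^2)^2$ for all $\alpha\in\H^2(M,\R)$. Put $\alpha=\theta+xL$ and compare the coefficients of $x^2$, using $\int L^2\theta^2=2d$ and $\int c_2L^2=0$.
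\end{proof}

\section{A lower bound}

\begin{proposition}\label{lower}
We have $\nu\geq b_2+7$, and equality implies that $b_3=0$.
\end{proposition}

Let $V$ be the local system $R^1\pi_*\Q$ on the smooth locus, and let $\mathcal P_i$ be the perverse cohomology sheaf of $R\pi_*\Q$ extending $\wedge^iV$. We number cohomology groups as for local systems and omit Tate twists. By~\cite{sy}, $\H^1(B,\mathcal P_1)\cong\T$ and $\dim\H^2(B,\mathcal P_1)=b_3/2$. Summands of $\mathcal P_1$ with proper support contribute only algebraic classes to $\H^1$, so $\IH^1(B,V)\cong\T$.

\begin{lemma}\label{variation}
The period map of $V$ is generically finite, and a very general fibre of $\pi$ has Picard number one.
\end{lemma}

\begin{proof}
The invariants of $\wedge^2V$ are spanned by $\theta$, so $V_\R$ is an irreducible variation of Hodge structure. By Bakker~\cite{bakker}, the period map is generically finite or constant. Suppose it is constant. Then $V^{1,0}$ is an irreducible local system. Singular fibres exist because $\T\neq0$, and their monodromies on $V^{1,0}$ have exactly one non-real eigenvalue. So $V^{1,0}\not\cong V^{0,1}$, and $\mathrm{End}(V)$ is a quadratic field of Hodge endomorphisms. It acts on $\T$, a contradiction.

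If a very general fibre had larger Picard number, the period image would be a Humbert surface. Then $V_\R$ would split locally into two subvariations, which some local monodromy must exchange. That is impossible, since each local monodromy has $1$ as an eigenvalue but not $-1$.
\end{proof}

We can now prove Proposition~\ref{lower}.

\begin{proof}
Let $\kappa$ be the sum of $\mathrm{rank}(g-1)$ over the local monodromies $g$ on $\ell$. Then $\nu\geq\kappa$, and equality forces every fibre over $\ell$ to be irreducible. Since $V$ has no invariants, $\dim\IH^1(\ell,V)=\kappa-8$.

Pull back $\mathrm{IC}(V)$ to the incidence variety and push it forward to the dual plane $B^*$. This Radon transform is invertible modulo constant sheaves~\cite{brylinski}, so the result is the sum of a constant sheaf and one simple Hodge module $\mathcal W$. The projective bundle formula shows that the constant sheaf is $\T$, and that
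$$\H^1(B^*,\mathcal W)\cong\IH^2(B,V),\qquad\H^2(B^*,\mathcal W)\cong\T.$$
For general $b\in B$, the preimage of the line $b^\perp\subset B^*$ is the blow-up of $B$ at $b$. Hence
\begin{equation}\label{inversion}
\H^1(b^\perp,\mathcal W)\cong V_b\oplus\IH^2(B,V).
\end{equation}
The generic rank of $\mathcal W$ is $r=\kappa-b_2-6$.

Suppose $r=0$. By~(\ref{inversion}), $\mathcal W$ is supported on a curve, and for very general $b$ the simple Hodge structure $V_b$ is a summand of one of its stalks. This contradicts the generic finiteness of the period map. Therefore $\nu\geq\kappa\geq b_2+7$.

Now suppose that equality holds. A summand of $\mathcal P_3\cong\mathcal P_1$ with proper support would give either an extra class in $\H^4$ of a fibre over $\ell$, or a class in $\H^5$ of a fibre. So $\mathcal P_1=\mathrm{IC}(V)$. Since $r=1$, the module $\mathcal W$ defines a double cover of $B^*$. Let $\Sigma$ be a resolution, and let $C\subset\Sigma$ be the preimage of a general line. The isomorphisms above give
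$$p_g(\Sigma)=1,\qquad q:=q(\Sigma)=b_3/4,\qquad C^2=2,\qquad g(C)=q+2,\qquad K_\Sigma\cdot C=2q.$$

Assume $q\geq1$. The covering involution acts by $-1$ on both $\H^{1,0}$ and $\H^{2,0}$. So any two one-forms have zero wedge product, and the Albanese map is a fibration over a curve of genus $q$. A general fibre $D$ is not preserved by the involution, so it maps birationally to a plane curve of degree $m=C\cdot D$. As $\Sigma$ is not ruled, $m\geq3$.

If $q\geq2$, then $2q+2\geq m(2q-2)$ forces $C$ to be an \'etale triple cover of a fixed curve. This contradicts~(\ref{inversion}) and Lemma~\ref{variation}. Thus $p_g=q=1$, and $\Sigma$ is properly elliptic or of general type.

In the first case $D$ is an elliptic fibre, and the canonical bundle formula gives $m\leq K_\Sigma\cdot C=2$, which is false. In the second case, let $K_0$ be the pullback of the canonical class of the minimal model. Then $K_0^2\geq2p_g=2$ by~\cite{debarre82}, and $K_0\cdot C\leq2$. By the Hodge index theorem $K_0-C$ is numerically trivial, and $C$ misses the exceptional curves. Adjunction on the hyperelliptic genus three curve $C$ shows that $K_0-C$ is trivial on $C$. Since $\pi_1(C)\to\pi_1(\Sigma)$ is onto, $K_0\sim C$, and so $p_g\geq3$. This contradiction proves that $q=0$.
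\end{proof}

\section{Upper bounds}

Let $\Gamma\subset\mathrm{Sp}(\Lambda)$ be a subgroup of finite index containing $t_\gamma$ for each $\gamma$ in the vanishing list. A modular form $F$ of weight $(j,w)$ for $\Gamma$ is a holomorphic section of $\Sym^j\otimes\det^w$ of the Hodge bundle. We view it as a polynomial of degree $j$ in a tangent vector $v=(v_1,v_2)$ of the abelian surface. Characters of finite order are allowed, since they disappear on taking a power. Let $\ord_\gamma F$ be the order of $F$ in the boundary coordinate corresponding to $t_\gamma$.

\begin{proposition}\label{upper}
If $F$ is nonzero at the period point of a very general fibre, then
$$\sum_\gamma\ord_\gamma F\leq3w+j,$$
where the sum is over the vanishing list.
\end{proposition}

\begin{proof}
Evaluate $F$ on the conormal bundle $\O_\ell(-1)\subset\Omega_B|_\ell$. This gives a nonzero section of $\O_\ell(3w+j)$, holomorphic away from the singular fibres. At a fibre of type $\mathrm I_k$ it has order at least $k\ord_\gamma F$.

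At any other singular fibre, expand $F$ in powers of $\epsilon$ and $v_1$, and let $m$ be the lowest total degree that occurs. An element of $\Gamma_E$ divides $\epsilon$ and $v_1$ by the automorphy factor of $\tau_1$, and changes $\tau_2$ and $v_2$ only by terms quadratic in $(\epsilon,v_1)$. So for general $\tau_2$, a nonzero coefficient of degree $m$ is a modular form in $\tau_1$ of weight $w+m$ for $\Gamma_E$. Its order at the cusp $e_i$ is at least $\ord_{e_i}F$. The valence formula gives
$$\frac{w+m}\rho\geq\begin{cases}\mu\ord_{e_1}F=\mu\ord_{e_2}F&\text{if }G=0,\\ \ord_{e_1}F+\ord_{e_2}F&\text{if }G\neq0.\end{cases}$$
On the other hand, $\epsilon$ and $v_1$ are $O(s)$, and the frame of $\det T_B$ contributes a factor $s^w$. So our section has order at least $(w+m)/\rho$ in $t$. Summing over the singular fibres completes the proof.
\end{proof}

Let $a_1,\ldots,a_l$ be positive integers with $l\leq8$ and $\sum a_i^2=2d$, and let $\vartheta$ be the odd Jacobi theta function. The Gritsenko lift of
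$$\eta(\tau)^{24-3l}\,\vartheta(\tau,a_1z)\cdots\vartheta(\tau,a_lz)$$
is a modular form $F_a$ of weight $(0,12-l)$ for the paramodular group $\mathrm{Sp}(\Lambda)$. By Theorem~8.2 of Gritsenko, Poor, and Yuen~\cite{gpy} it is a Borcherds product. It therefore vanishes only on Humbert surfaces, and by Lemma~\ref{variation} we may apply Proposition~\ref{upper} to it. If $l\leq7$, or if the $a_i$ include both an odd and an even number, then the Jacobi form is cuspidal, and hence so is $F_a$~\cite{gritsenko}. In that case $\ord_\gamma F_a\geq1$ for every $\gamma$.

\begin{corollary}\label{table}
We have $\nu\leq24$ if $d=2$, $\nu\leq18$ if $d=3$, and $\nu\leq15$ if $d=5$. If $d\notin\{1,2,3,4,5,6,8,9,12\}$ then $\nu\leq12$.
\end{corollary}

\begin{proof}
For the first three bounds take $a=(1^4)$, $(1^6)$, and $(2,1^6)$, where exponents denote repetitions. The odd positive integers that are not sums of six positive squares are $1,3,5,7,11,13,19$ (Chapter~6 of~\cite{grosswald}). So in the last case $2d-5$ is such a sum, and we can take $l=8$, $a_1=1$, and $a_2=2$.
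\end{proof}

For $d=2$ we also need a vector-valued form.

\begin{lemma}\label{two}
If $d=2$ then $3\nu_1+\nu_2\leq60$.
\end{lemma}

\begin{proof}
Each of the three nonzero elements $x\in\Lambda^\vee/\Lambda$ gives a unimodular lattice $\Lambda_x=\Lambda+\Z x$. The corresponding principally polarized surface has a two-torsion point $y_x$ generating $\Lambda^\vee/\Lambda_x$, and exactly one pair of odd theta characteristics differs by $y_x$. Let $F$ be the product of the gradients at the origin of the six theta functions obtained in this way. It has weight $(6,3)$ for $\mathrm{Sp}(\Lambda)$, and it is nonzero on simple surfaces because their theta divisors are smooth.

Recall the behaviour at the cusp given by a primitive vector $\gamma'\in\Lambda_x$. Four odd gradients have order $1/8$. The other two have order $0$, and their characteristics differ by $\gamma'/2$. Two characteristics differing by $y$ have the same order if and only if $\langle y,\gamma'\rangle\in\Z$.

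If $\delta(\gamma)=1$, then $\gamma'=\gamma$, $\langle y_x,\gamma\rangle\in\Z$, and $y_x\neq\gamma/2$ for every $x$. Hence $\ord_\gamma F\geq3/4$. If $\delta(\gamma)=2$, take $x=\gamma'=\gamma/2$. Then $t_\gamma=t_{\gamma'}^2$ and $\langle y_x,\gamma'\rangle\notin\Z$, so $\ord_\gamma F\geq1/4$. Now apply Proposition~\ref{upper}.
\end{proof}

\section{The invariant $b_{\Theta_2}$}

Let $K(\theta)=\Lambda^\vee/\Lambda\cong(\Z/d)^2$. It meets the circle $\R\gamma/\Z\gamma$ in a cyclic group of order $\delta(\gamma)$, and $t_\gamma$ acts trivially on its $n$-torsion whenever $n\delta(\gamma)\mid d$.

Translation by a monodromy-invariant $y\in K(\theta)$ is a symplectic birational map $h_y$ of $M$. It is trivial on $\T$. It fixes the isotropic class $L$, so it is also trivial on the rank two lattice $\mathrm{NS}(M)$. Thus $h_y$ fixes an ample class, and it is an automorphism acting trivially on $\H^2(M)$.

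\begin{lemma}\label{isolated}
Suppose that $d$ is a prime power and $\nu_d=0$. If $y$ is invariant and does not lie on $\R\gamma/\Z\gamma$ for any $\gamma$ in the vanishing list, then $h_y$ has finitely many fixed points.
\end{lemma}

\begin{proof}
A fixed component of positive dimension is a symplectic surface. It cannot lie in a fibre, so it contains a point over $\ell$, necessarily a critical point of $\pi$. Take an invariant Milnor fibre there, and join a point to its image under $h_y$ by a path in it. The translates of this path form a loop representing a multiple of a lift of $y$. Hence $y$ lies in the subtorus spanned by the vanishing cycles.

For type $\mathrm I_k$ this contradicts the hypothesis. For the other types we get $y\in E$. If $G\neq0$, then invariance puts $y$ on the circle of $e_1$. If $G=0$, then $a$ is prime to $d/a$ and $a\neq d$, so $a=1$ and $K(\theta)\cap E=0$.
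\end{proof}

We now prove Theorem~\ref{main}.

\begin{proof}
If $b_2\leq4$ then~(\ref{sawon}) gives $b_{\Theta_2}(M)\leq-448$. So suppose that $5\leq b_2\leq8$ and $N\neq243$.

If $d\notin\{1,2,3,4,5,6,8,9,12\}$, then $b_2+7\leq\nu\leq12$. Proposition~\ref{lower} gives $(b_2,b_3)=(5,0)$, and so $N=243$. Hence $d$ lies in this set. Since $dN$ is a square and $240\leq N\leq252$, we are left with
$$(d,N)=(2,242),\quad(5,245),\quad(8,242).$$

{\em The case $d=2$.} Lemma~\ref{degree} gives $2\nu_1+\nu_2=44$, so $\nu_1\leq16$ by Lemma~\ref{two}. Then $\nu=44-\nu_1\geq28$, contradicting Corollary~\ref{table}.

{\em The case $d=5$.} Here $5\nu_1+\nu_5=70$ and $\nu\leq15$, so $\nu_5=0$. Thus $K(\theta)\cong(\Z/5)^2$ acts on $M$. It has a fixed point, because the Euler characteristic $84$ is prime to $5$. Every subgroup $(\Z/5)^2$ of $\mathrm{Sp}_4(\C)$ has a nontrivial element with eigenvalue $1$. This contradicts Lemma~\ref{isolated}.

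{\em The case $d=8$.} Here $(b_2,b_3)=(6,0)$, so $\nu\geq13$. Lemma~\ref{degree} can be written as
\begin{equation}\label{eight}
4\nu_2+6\nu_4+7\nu_8=8\nu-88.
\end{equation}
For each of the three points $x\in K(\theta)$ of order two, $\Lambda_x=\Lambda+\Z x$ has type $(1,4)$. Let $F_x$ be the weight four form $F_{(1^8)}$ for this lattice. By the Fourier expansion of the lift, it vanishes along the two standard boundary components, where $\delta=1$ or $4$. If $x=\gamma/2$, then passing to $\Lambda_x$ halves $\delta$, and $t_\gamma$ becomes the square of a primitive transvection. If $x\neq\gamma/2$, then nothing changes unless $\delta=8$; in that case $\delta$ becomes $4$ and the primitive transvection is $t_\gamma^2$. We obtain the following lower bounds for $\ord_\gamma F_x$.
$$\begin{array}{|c|cccc|}\hline
\delta(\gamma)&1&2&4&8\\ \hline
x=\gamma/2&-&2&0&2\\
x\neq\gamma/2&1&0&1&1/2\\ \hline\end{array}$$
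Proposition~\ref{upper} applied to $\prod_xF_x$ gives $3\nu-\nu_2-\nu_4\leq36$. Together with~(\ref{eight}) this yields
$$2\nu_4+7\nu_8\leq56-4\nu\leq4.$$
So $\nu_8=0$, and all three points $x$ are invariant.

If $\nu_4=0$, let $y\in K(\theta)$ have order four; it is invariant and satisfies the hypothesis of Lemma~\ref{isolated}. If $\nu_4>0$, then $\nu=13$ and $(\nu_1,\nu_2,\nu_4)=(10,1,2)$. Let $x=\gamma/2$ for the entry with $\delta=2$, and apply Proposition~\ref{upper} to $F_x$ alone. The entries with $\delta\leq2$ already contribute $12$, so $\gamma/2=x$ for both entries with $\delta=4$. In this case let $y\neq x$ have order two.

In either case $h=h_y$ has finitely many fixed points. It acts trivially on $\H^2(M)$, and $b_3=0$. The holomorphic Lefschetz formulas for $\O_M$ and $\Omega^1_M$ therefore read
$$\sum\frac1{\det(1-dh)}=3,\qquad\sum\frac{\operatorname{tr}dh}{\det(1-dh)}=-2h^{1,1}=-8.$$
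The determinants are positive, so $-8/3$ is a weighted average of the traces. But every trace equals $-4$ if $h$ has order two, and every trace is at least $-2$ if $h$ has order four. This contradiction completes the proof.
\end{proof}

\section{Fibres of type $(1,3)$}

In this section we prove Theorem~\ref{kummer}. We first encode a single $(1,3)$-polarized abelian surface $P$ by two binary cubics.

Let $\la$ be the Lie algebra of $P$. If $P$ is not a polarized product, then $|\theta|$ defines a finite morphism $\phi:P\to\Pi=\P^2$ of degree six (Section~10.1 of~\cite{bl}). A level structure identifies the action of $K(\theta)$ on $\Pi$ with that of the projective Heisenberg group $\mathcal H$, and determines $\phi$ up to translation. Let $G_0,G_1$ span the Hesse pencil $\H^0(\Sym^3T_\Pi\otimes\omega_\Pi)^{\mathcal H}$. Write $(\ ,\ )_3$ for the invariant alternating pairing on binary cubics.

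\begin{lemma}\label{algebra}
These data determine a tensor $\beta=G_0\otimes c_0+G_1\otimes c_1$, with $c_i\in\Sym^3\la^*\otimes\det\la$ and $(c_0,c_1)_3=0$. The differential $p=d\phi$ identifies $P$ with a subscheme $P_\beta$ of the total space of $T_\Pi\otimes\la^*$, whose equations depend polynomially on $\beta$ alone.
\end{lemma}

\begin{proof}
The components of $p$ give a map $W=\Omega_\Pi\otimes\la\to\phi_*\O_P$. Put $J=\det p$. The trace of two-forms,
$$\langle u\rangle=\mathrm{Tr}_\phi(u/J)\in\omega_\Pi\otimes\det\la,$$
is holomorphic for $u\in\phi_*\O_P$. We have $\H^0(\Sym^iT_\Pi\otimes\omega_\Pi)=0$ for $i\leq2$, and $\langle J\rangle=6$. So $\langle1\rangle=\langle W\rangle=0$, and $g(u,v)=\langle uv\rangle$ is a fixed nonzero multiple of the determinant form on $W$. The Gram matrix of $1,W,J$ is therefore invertible, and these elements give a local basis of $\phi_*\O_P$.

Define $\beta(u,v,w)=\langle uvw\rangle$ on $W$. This tensor is $\mathcal H$-invariant, and $\H^0(T_\Pi)$ has no invariants, so $\beta$ has the stated form.

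Locally there is a unique $J'$ with $\langle J'\rangle=1$ and $\langle J'W\rangle=\langle J'^2\rangle=0$. Put $\alpha(u,v)=\langle uvJ'\rangle$, and let $\beta_{uv}\in W$ be dual to $\beta(u,v,\cdot)$. Then
\begin{align*}
uv&=\alpha(u,v)+\beta_{uv}+g(u,v)J',\\
\langle uvwz\rangle&=\alpha(u,v)g(w,z)+g(u,v)\alpha(w,z)+g(\beta_{uv},\beta_{wz}).
\end{align*}
The symmetry of the second line in $v$ and $w$ expresses the Kulkarni-Nomizu product of $\alpha$ and $g$ quadratically in $\beta$. That product is injective in rank four, so $\alpha$ is a quadratic function of $\beta$.

The trace-free part of the first line gives nine quadratic equations, which define $P_\beta$. Their leading terms generate an ideal of colength $1+4+1$. So $P_\beta$ is finite over $\Pi$ with fibres of length at most six. Since $W$ generates the algebra $\phi_*\O_P$, we get $P=P_\beta$.

Finally, take $u=\xi\otimes a_1$ and $v=\xi\otimes a_2$, where $a_1,a_2$ is a basis of $\la$. They span an isotropic plane, so $g(\beta_{uu},\beta_{vv})=g(\beta_{uv},\beta_{uv})$. Expanding this gives $\mathrm{Jac}(G_0,G_1)(\xi)\cdot(c_0,c_1)_3=0$, where $G_0,G_1$ are viewed as binary cubics in $\xi$. At a general point of $\Pi$ their Jacobian is nonzero.
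\end{proof}

Now let $\pi:M\to B$ be as in Section~2, with $d=3$. Then $N=243$, so $3\nu_1+\nu_3=54$. Since $\nu\leq18$, we have $\nu=\nu_1=18$. Thus $K(\theta)$ is constant, and we fix a level structure on it.

\begin{lemma}\label{hesse}
The tensors $c_0,c_1$ of the fibres extend to sections of $\Sym^3T_B\otimes\omega_B$, that is, to cubic forms $\Phi_0,\Phi_1$ on $B^*$. In suitable coordinates they span the Hesse pencil.
\end{lemma}

\begin{proof}
Because $\nu_3=0$, near each singular fibre the period lattice can be generated by $(1,0)$, $(0,3)$, $(\tau_1,\epsilon)$, and $(\epsilon,\tau_2)$. The weight six cusp form $F_{(1^6)}$ vanishes to order at least six along the product locus $\epsilon=0$, since its leading Taylor coefficient is an elliptic cusp form. This form gives equality in Proposition~\ref{upper}. By the proof of that proposition:
\begin{itemize}
\item no smooth fibre over $\ell$ is a polarized product;
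\item at a fibre of type $\mathrm I_k$, the limit of $\epsilon$ is not in $3\Z+\tau_2\Z$;
\item at any other singular fibre, $\epsilon/s$ is a unit.
\end{itemize}

Let $u$ be a vector of theta functions embedding $\C/(3\Z+\tau_2\Z)$ as a plane cubic. Then
$$\phi(z)=\Big[\sum_{m\in\Z+\frac12}e^{\pi im^2\tau_1+2\pi im(z_1+\frac12)}\,u(z_2+m\epsilon)\Big].$$
At a fibre of type $\mathrm I_k$ this converges to $[u(z_2+\epsilon/2)-e^{-2\pi iz_1}u(z_2-\epsilon/2)]$. At the other singular fibres put $z_1=\epsilon y$, so that $dy,dz_2$ is a frame of $T_B$. Then $\phi$ converges to $[y\,u(z_2)+u'(z_2)/2\pi i]$.

The limits sweep out a family of secant lines, respectively the tangent lines, and six of these pass through a general point of $\Pi$. So all six preimages of that point converge, and in a frame of $T_B$ the differential $p$ has an invertible limit at each of them. Hence $\beta=\mathrm{Tr}(p^3/J)$ stays bounded. It is therefore regular in codimension one, and so on all of $B$. The cubic $c_i(b)$ is the restriction of $\Phi_i$ to the line $b^\perp$.

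For every $b\in\ell$ we have seen that $P_{\beta(b)}$ has a point with $\det p\neq0$. It follows that $c_0(b)$ and $c_1(b)$ have no common double root. Otherwise a one-parameter subgroup of $\mathrm{SL}(\la)$ would move $\beta(b)$ to $0$, and hence $p$ to $0$, while preserving $\det p$. Consequently $\Phi_0$ and $\Phi_1$ have no common singular point. They are also linearly independent, by Lemma~\ref{variation}, since a single binary cubic has no moduli.

We claim that the pencil has a smooth member. If not, then by Bertini a general member is singular at a base point, at which another member is smooth. The relation $(c_0,c_1)_3=0$ on lines through that point makes it a triple point. This point must move along a fixed line of the pencil. Bertini applied to the residual conics shows that the line is fixed with multiplicity two, which gives a common singular point.

Write a smooth member as $x^3+y^3+z^3+\lambda xyz$. The cubics whose pairing with it vanishes on every line form an $\mathcal H$-module. The nontrivial eigenvectors of $\mathcal H$ are permuted transitively, up to scale, by its normalizer, and one of them is $x^3+\omega y^3+\omega^2z^3$ with $\omega=e^{2\pi i/3}$. On the line $z=0$ this pairs nontrivially with every smooth Hesse cubic. So the module lies in the Hesse pencil.
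\end{proof}

Thus $\pi$ determines a point $[\beta]\in\P(\C^2\otimes\C^2)=\P^3$, and this point determines its generic Albanese surface $P$.

Let $(A,H)$ be a $(1,3)$-polarized abelian surface that is not a polarized product. The surfaces $\ker(\mathrm{Jac}\,C\to A)$, for $C\in|H|$, form Debarre's system~\cite{debarre99}. They have type $(1,3)$, and they are the Albanese surfaces of a Lagrangian fibration on a deformation of $K_2(A)$.

\begin{lemma}\label{debarre}
The family $P$ is isomorphic over $\C(B)$ to Debarre's system for some such $(A,H)$.
\end{lemma}

\begin{proof}
For very general $A$ the preceding discussion applies to Debarre's fibration. The group $K(H)$ acts on it by translating curves. It acts trivially on $K(\theta)$, which lies in $\mathrm{Pic}^0(A)\subset\mathrm{Jac}\,C$. So in Heisenberg coordinates on $|H|$, the cubics $\Phi_i$ lie in the Hesse pencil. We obtain a rational map to $\P^3$ from a finite cover of the moduli space of pairs $(A,H)$. It is dominant, because $\beta$ determines $\IH^1(B,V)\cong\H^2(A,\Q)_{\mathrm{prim}}$, which has three moduli.

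Choose an algebraic arc $A_\lambda$, $\lambda\neq0$, through a general point of this space, with $\beta_\lambda\to\beta$. For general $b$ the schemes $P_{\beta_\lambda(b)}$ form a smooth family across $\lambda=0$. Let $\ell'$ be the complement in $\ell$ of small discs around the points where this fails. The maps
$$\H^1_c(\ell',V)\longrightarrow\IH^1(\ell,V_\lambda)$$
preserve cup products, and their images are invariant under the monodromy in $\lambda$. At $\lambda=0$ the map is onto. So the invariant subspace contains a positive plane, coming from $\T$. For $\lambda\neq0$ the target has signature $(2,8)$ and contains $\H^2(A_\lambda,\Q)_{\mathrm{prim}}$, by the Leray spectral sequence of the pencil $\ell$ on $A_\lambda$. The monodromy thus lies in a compact group and preserves a lattice, so it has finite order. After a base change, $A_\lambda$ and its Heisenberg coordinates extend to $\lambda=0$.

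If $A_0$ were a polarized product $E_1\times E_2$, a general member of $|H|$ would consist of $E_2$ and three copies of $E_1$. Then $P$ would be isogenous to $E_1^2$, contradicting Lemma~\ref{variation}. So $A_0$ is not a product. Its Debarre system and $P$ are reductions at $\lambda=0$ of the same abelian surface, and hence they are isomorphic.
\end{proof}

To prove Theorem~\ref{kummer}, it remains to identify the torsor.

\begin{proof}
The deformation in Section~2 can be chosen to preserve the given fibration, and hence $d$. Take $(A,H)$ as in Lemma~\ref{debarre}, so that $B=|H|$. The universal curve $\mathcal C\to B$ is also a $\P^1$-bundle over $A$. Let $C$ be its generic fibre, defined over $k=\C(B)$.

The generic fibre of $\pi$ embeds in the induced torsor under $\mathrm{Jac}\,C$. Since $\H^3(k,\mathbb G_m)=0$, the map $\Br(C)\to\H^1(k,\mathrm{Pic}\,C)$ is onto. So this torsor parametrizes $\alpha$-twisted line bundles of some degree, for a class $\alpha\in\Br(C)$. We will show that $\alpha$ can be taken in $\Br(A)$.

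First we describe the members of $|H|$ that are not integral. By the Hodge index theorem such a member contains an elliptic curve $E$, and $H\cdot E$ is $2$ or $3$. In degree three the class $H-E$ is also elliptic, and there are only finitely many such members. In degree two $H-E$ is a principal polarization, and the members form one curve in $B$, birational to $A/E$. If $H-E$ is irreducible, then $E_1=E$ is the only elliptic subgroup of degree two, and we put $I=\{1\}$. Otherwise $H\equiv E_1+E_2+E_3$ with $E_i\cdot E_j=1$ for $i\neq j$; these are the only ones, and we put $I=\{1,2\}$. So there is at most one such curve in $B$. If there is none, put $I=\emptyset$.

The classes $H$ and $E_i$, $i\in I$, extend to a basis of $\mathrm{NS}(A)$. Indeed, their discriminant is $6$, $-4$, or $2$, and in the second case none of $H$, $E$, $H-E$ is divisible by two.

The torsor is trivial over the strict henselization of $B$ at the generic point of any curve $\Delta$, because the fibre of $\pi$ there is reduced. So $\alpha$ vanishes after that base change. Hence the residue of $\alpha$ along a component $D$ of $\mathcal C|_\Delta$ is pulled back from a class $\chi_D\in\H^1(\C(\Delta),\Q/\Z)$. The second residues of $\alpha$ sum to zero along every curve in a fibre $\mathcal C_b$. Taking classes of these curves in $A$ gives
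$$\sum_D\partial_b(\chi_D)\,[D]=0\quad\text{in }\mathrm{NS}(A)\otimes\Q/\Z,$$
where $[D]$ is the class of a general fibre of $D$. Over each $\Delta$, select the component of class $H$ or $H-\sum_IE_i$. The coefficient of $H$ above says that the selected classes $\chi_D$ have total residue zero at every $b$. By the Artin-Mumford sequence~\cite{am}, they are the residues of a class in $\Br(k)$, which we subtract from $\alpha$.

Now $\alpha$ can ramify only along the components of class $E_i$, $i\in I$. These are rational sections of $\mathcal C\to A$, with residues pulled back from $A/E_i$. By Faddeev reciprocity over $\C(A)$, these residues sum to zero. The map $A\to A/E_1$ has connected fibres, and $A\cong A/E_1\times A/E_2$ if $I=\{1,2\}$. So each residue vanishes, and $\alpha\in\Br(\mathcal C)=\Br(A)$.

We obtain a generically injective rational map from $M$ to a moduli space of stable $\alpha$-twisted sheaves on $A$, with Mukai vector of square six. For a generic polarization this space is smooth and projective, and its Albanese fibres are deformations of $K_2(A)$. For $\alpha=0$ this is Yoshioka's theorem~\cite{y01}. The twisted case follows by the deformation argument of Section~3 of~\cite{y06}. Namely, the moduli space varies smoothly when $A$ is deformed together with $H$, the polarization, and a lift of $\alpha$ to $\H^2(A,\mu_n)$, and $\alpha$ becomes trivial on a dense subset of the base.

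Since $b_1(M)=0$, the image of $M$ lies in one Albanese fibre, so $M$ is birational to that fibre. Birational hyperk\"ahler manifolds are deformation equivalent~\cite{huybrechts}.
\end{proof}

\section{Applications}

Theorem~\ref{main} reduces Guan's nineteen pairs of Betti numbers with $b_2\geq5$ to four.

\begin{corollary}\label{betti}
Let $M$ be a hyperk\"ahler fourfold with $b_2\geq5$ that is not a deformation of $S^{[2]}$. Then
$$c_2^2[M]=756,\qquad c_4[M]=108,\qquad\hat A^{1/2}[M]=\frac{27}{32},$$
and $(b_2,b_3)$ is $(7,8)$, $(6,4)$, or $(5,0)$. In particular, no hyperk\"ahler fourfold has $b_2=8$.
\end{corollary}

\begin{proof}
Substitute $N=243$ into the formulas of Section~3 of~\cite{sawon21}.
\end{proof}

\begin{corollary}\label{ring}
Let $M$ be a hyperk\"ahler fourfold with $b_2\geq5$, and suppose that $l,m\in\H^2(M,\Z)$ satisfy $\int l^4=0$ and $\int l^2m^2=6$. Then $M$ is a deformation of $K_2(A)$. This applies whenever $M$ has the integral cohomology ring of $K_2(A)$.
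\end{corollary}

\begin{proof}
Deform $M$ to a Lagrangian fibration with $L$ proportional to $l$. The class $L$ is primitive~\cite{kv,kos}, so $l=iL$ for an integer $i$. The class $m$ restricts to $j\theta$ on a fibre, for an integer $j$. Then $6=2di^2j^2$, so $d=3$ and Theorem~\ref{kummer} applies. On $K_2(A)$, the standard basis of a hyperbolic plane in $\H^2$ gives such classes.
\end{proof}

\begin{remark}
A new deformation type with $b_2\geq5$ would have $d=3j^2$ with $j\geq2$ for each of its Lagrangian fibrations. If $b_2\geq6$, then Proposition~\ref{lower} and Corollary~\ref{table} leave only $d=12$.
\end{remark}

\section{Comparisons to other work}

Beckmann and Song derived the four pairs of Betti numbers above from a conjecture on the Fujiki constant of $\mathrm{ch}_4$ (Corollary~1.3 of~\cite{bs}). Corollary~\ref{betti} proves that conclusion for $b_2\geq5$. Their conjecture also prescribes the scale of the integral Beauville-Bogomolov form, which we do not determine.

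Debarre, Huybrechts, Macr\`i, and Voisin~\cite{dhmv} proved that classes with $\int l^4=0$ and $\int l^2m^2=2$ force $M$ to be a deformation of $S^{[2]}$. Their Theorem~9.3 gives numerical restrictions for a few further small values of $\int l^2m^2$. Theorem~\ref{main} needs no bound on this number, and Corollary~\ref{ring} is the Kummer counterpart of their characterization.

Our strategy owes much to Fu, Wang, and Zheng. They compared $\IH^1(\ell,V)$ with slope inequalities on moduli spaces of principally polarized abelian varieties~\cite{fwzlin,fwz4,fwz6}. They also used the Radon transform to prove that $b_2\leq23$ in dimensions twenty and above~\cite{fwzhigh}, and identified torsors with moduli spaces of twisted sheaves on K3 surfaces. In dimension four their theorem concerns $b_2=23$. We reach small $b_2$ by keeping the polarization of the fibres, since paramodular forms of weight four give much stronger bounds than forms on a principally polarized quotient.

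Finally, Lemma~\ref{hesse} is modelled on Markushevich's construction of a plane sextic from a Lagrangian family of genus two Jacobians~\cite{markushevich}. The Lefschetz formulas in Section~5 are used in the manner of Camere~\cite{camere}.

\end{document}
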